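\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newcommand{\ER}{\mathbb{R}}
\newcommand{\PE}{\mathbb{P}}
\newcommand{\ES}{\mathbb{E}}
\newcommand{\CM}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\Hzero}{\mathbf{(H_0)}}
\newcommand{\Hun}{\mathbf{(H_1)}}
\newcommand{\Hpun}{\mathbf{(H'_1)}}
\newcommand{\Hdeux}{\mathbf{(H_2)}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Optimal rate of convergence to equilibrium of fractional driven stochastic differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
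\maketitle

\begin{abstract}
We consider stochastic differential equations driven by a fractional Brownian motion with Hurst parameter $H$, with an invertible diffusion coefficient and a drift satisfying a Lyapunov condition. In this generality, the best known bound on the total variation distance to equilibrium is of order $t^{-1/8+\varepsilon}$. When $H>1/2$, we prove that this distance is at most $C\exp(-c\,(t/\log\log t)^{2-2H}\log t)$, and that the order of the exponent is optimal, logarithms included. When $H\le 1/2$, we prove that the convergence is exponential (for $H>1/4$ if the noise is multiplicative, for every $H>0$ if it is additive). In the additive setting of Hairer \cite{hairer}, the convergence is exponential for every $H\in(0,1)$. The proofs rest on a splitting of the noise which turns the solution into a Markov chain in a random environment, so that no asymptotic coupling is needed.
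\end{abstract}

\noindent\textit{Keywords}: Fractional Brownian motion; Multiplicative noise; Rough paths; Rate of convergence to equilibrium; Coupling; Random environment.

\medskip
\noindent\textit{AMS classification (2020)}: 60G22, 60H10, 37A25.

\section{Introduction}

A dissipative and elliptic diffusion forgets its initial condition exponentially fast. This paper is about what remains of this fact when the Brownian motion is replaced by a noise with memory. We study the $\ER^d$-valued Stochastic Differential Equation (SDE)
\begin{equation}\label{eq:sde}
dX_t=b(X_t)\,dt+\sigma(X_t)\,dB_t,
\end{equation}
where $(B_t)_{t\in\ER}$ is a $d$-dimensional fractional Brownian motion (fBm) with Hurst parameter $H\in(0,1)$ and $\sigma$ takes its values in the set of $d\times d$ matrices.

The ergodic theory of \eqref{eq:sde} goes back to Hairer \cite{hairer}, Hairer and Ohashi \cite{HO} and Hairer and Pillai \cite{HP}. For constant $\sigma$ and a drift which contracts large distances, Hairer showed that the total variation distance to the stationary regime is $O(t^{-\alpha+\varepsilon})$, with $\alpha=1/8$ if $H>1/4$ and $\alpha=H(1-2H)$ otherwise. Fontbona and Panloup \cite{FP} obtained the rate $t^{-1/8+\varepsilon}$ for multiplicative noise and $H>1/2$, assuming a Lyapunov condition on $b$ and that $\sigma^{-1}$ is a Jacobian matrix. Deya, Panloup and Tindel \cite{DPT} removed the latter condition for smooth, uniformly elliptic coefficients and reached $H>1/3$, with the same rate. They point out that this rate is not believed to be optimal.

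To our knowledge, faster rates have been obtained only for additive noise and for drifts which are contractive or nearly so. Panloup and Richard \cite{PR} proved a stretched exponential bound when $b$ has no repulsive region. Li and Sieber \cite{LS} proved an exponential bound when the repulsion is below a small threshold, and asked whether exponential convergence breaks down when the repulsion is strong.

Our aim is to determine the rate. For $t\ge16$, set
\begin{equation}\label{eq:rate}
r_H(t)=\begin{cases} t&\text{if } H\le \frac12,\\[1mm]
\Big(\dfrac{t}{\log\log t}\Big)^{2-2H}\log t&\text{if } H>\frac12.\end{cases}
\end{equation}
We show that the distance to equilibrium is $O(e^{-c\,r_H(t)})$ under assumptions which are weaker than those of \cite{hairer,FP,DPT} (Theorem \ref{th:main}), and that the order $r_H$ cannot be improved under the assumptions of \cite{FP} (Theorem \ref{th:lower}). In the setting of \cite{hairer}, the convergence turns out to be exponential for every $H$, however strong the repulsion (Theorems \ref{th:main} and \ref{th:exp}).

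Let us explain where the gain comes from. In \cite{hairer,FP,DPT}, two solutions are coupled by acting, in an adapted way, on the Wiener processes of the Mandelbrot--Van Ness representation. Each action affects the whole future of the fBm. Once the positions have met, one has to keep acting forever in order to hold them together, and this may fail arbitrarily late. The polynomial rate comes from these late failures.

We do not use this representation. We write instead
\[
B=\tilde B+\sum_n\int_0^{\cdot}u_n(s)\,ds,
\]
where the $u_n$ are independent Gaussian step functions carried by disjoint time blocks, and $\tilde B$ is independent of them. All the memory is in $\tilde B$. Given the \emph{entire} path of $\tilde B$, the solution observed at the ends of the blocks is an inhomogeneous Markov chain, and two copies which have met stay together at no cost. Three things remain to be done.
\begin{itemize}
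\item We need a minorization condition. When $H<1/2$, the spectral density of the noise vanishes at the origin, which forces the $u_n$ to have zero integral. We show, by a fixed point argument, that the dissipation makes the system controllable in spite of this constraint.
\item We need many blocks on which the positions and $\tilde B$ are not too large. Each of the two driving noises is exactly an fBm and we never condition on failed attempts, so this follows from Gaussian concentration.
\item When $H>1/2$, the noise can keep a slope $a$ during a time $t$ with probability $\exp(-ca^2t^{2-2H})$. To bring the solutions back near the origin, we cancel this slope during a time of order $\log a$, which has probability $\exp(-Ca^2(\log a)^{2-2H})$. The largest $a$ for which such a cancellation occurs before time $t$ gives \eqref{eq:rate}.
\end{itemize}

Several ingredients come from earlier work. The pathwise Lyapunov inequality is due to \cite{FP,DPT}; we extend it with the flow decomposition used by Riedel and Scheutzow \cite{RS}. For drift and minorization conditions in a random environment, see \cite{GR,LRT}. The passage from a robust form of controllability to mixing is in the spirit of \cite{Sh}, and the use of Borell's inequality for rough paths follows \cite{FO}. Finally, splitting a stationary Gaussian process into independent parts is a standard tool for persistence probabilities (see e.g.\ \cite{FFN}), where the order $t^{2-2H}\log t$ also appears \cite{DM}.

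Section \ref{sec:results} contains the assumptions, the results and the scheme of coupling. The upper bounds are proved in Sections \ref{sec:split} to \ref{sec:proof}, and the lower bounds in Section \ref{sec:lower}. The pathwise estimates are proved in the appendix.

\section{Assumptions and main results}\label{sec:results}

The following notations and definitions are used throughout.
\begin{itemize}
\item $(\cdot|\cdot)$ and $|\cdot|$ are the Euclidean product and norm, $\Leb$ is the Lebesgue measure, and $\|\nu_1-\nu_2\|_{TV}=\sup_A|\nu_1(A)-\nu_2(A)|$. The letters $c$ and $C$ stand for positive constants whose values may vary.
\item A \emph{control} is an $\ER^d$-valued step function $u$ with finitely many jumps. For a continuous function $w$, we set $w\oplus u=w+\int_0^\cdot u(s)ds$.
\item As in \cite{FP}, $\mathcal{EQ}(\ER^d)$ is the set of $\mathcal C^1$-functions $V:\ER^d\to(0,\infty)$ with Lipschitz gradient such that $\liminf_{|x|\to\infty}V(x)/|x|^2>0$ and $|\nabla V|\le C\sqrt V$. Then $\sqrt V$ is Lipschitz and comparable to $1+|x|$.
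\item Let $\PE_H$ be the law of $B^-=(B_s)_{s\le0}$ on $\mathcal W=\mathcal C((-\infty,0],\ER^d)$. Following \cite{hairer,HO}, an \emph{initial distribution} is a probability $\mu_0(dx,dw)=\mu_0(w,dx)\PE_H(dw)$ on $\ER^d\times\mathcal W$. Its first marginal is $\bar\mu_0$. We denote by $X^{\mu_0}$ the solution of \eqref{eq:sde} such that the law of $X_0$ given $B$ is $\mu_0(B^-,\cdot)$, and by $X^x$ the solution started from a point $x$.
\item The law of $(X^{\mu_0}_t,(B_{t+s}-B_t)_{s\le0})$ is an initial distribution, denoted by $\mu_0\mathcal Q_t$, and $(\mathcal Q_t)_{t\ge0}$ is a semigroup. An initial distribution $\mu$ is \emph{invariant} if $\mu\mathcal Q_t=\mu$ for all $t$. In this case, $\bar{\mathcal Q}\mu$ is the law of the stationary process $(X^\mu_t)_{t\ge0}$.
\end{itemize}

Our first assumption is about regularity.

\smallskip
\noindent$\Hzero$: $b$ is locally Lipschitz, and we are in one of the following settings.
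\begin{itemize}
\item[(Y)] $H>1/2$, and $\sigma$ is bounded with a bounded and $\gamma$-H\"older derivative, for some $\gamma\in(\frac1H-1,1]$.
\item[(R)] $1/4<H\le1/2$, and $\sigma$ is of class $\mathcal C^5$, bounded together with its derivatives.
\item[(A)] $H\in(0,1)$ and $\sigma$ is constant.
\end{itemize}
Equation \eqref{eq:sde} is a Young equation in setting (Y) and a rough equation, driven by the canonical geometric lift of $B$, in setting (R). A constant $\sigma$ is always treated within setting (A). For stability, we assume either the Lyapunov condition of \cite{FP} or the contraction condition of \cite{hairer}. Below, $\beta_0$ and $\kappa_0$ are positive numbers.

\smallskip
\noindent$\Hun$: $b$ has at most linear growth and, for some $V\in\mathcal{EQ}(\ER^d)$,
\[
\forall x\in\ER^d,\qquad(\nabla V(x)|b(x))\le\beta_0-\kappa_0V(x).
\]
\noindent$\Hpun$: $\sigma$ is constant, $b$ has at most polynomial growth and
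\[
\forall x,y\in\ER^d,\qquad(b(x)-b(y)|x-y)\le\beta_0-\kappa_0|x-y|^2.
\]
The last assumption is pointwise ellipticity.

\smallskip
\noindent$\Hdeux$: $\sigma(x)$ is invertible for every $x\in\ER^d$.

\begin{theorem}\label{th:main}
Assume $\Hzero$, $\Hdeux$, and either $\Hun$ or $\Hpun$. Then there is a unique invariant distribution $\mu$. Moreover, there exist $c,C>0$ such that, for every initial distribution $\mu_0$ and every $t\ge16$,
\begin{equation}\label{eq:main}
\big\|\mathcal L\big((X^{\mu_0}_{t+s})_{s\ge0}\big)-\bar{\mathcal Q}\mu\big\|_{TV}\le Ce^{-c\,r_H(t)}+\bar\mu_0\big(|x|>e^{ct}\big).
\end{equation}
In particular, if $\int|x|^r\bar\mu_0(dx)<\infty$ for some $r>0$, the left-hand side is $O(e^{-c'r_H(t)})$ for some $c'>0$.
\end{theorem}

\begin{remark}
In setting (Y), $\Hzero$, $\Hun$ and the moment condition are those of the main theorem of \cite{FP}. We need neither the Jacobian structure of $\sigma^{-1}$ assumed there, nor the boundedness of $\sigma^{-1}$ assumed in \cite{DPT}. As in these papers, $X_0$ may depend on the past of the noise in an arbitrary way, but this past has law $\PE_H$: we do not consider laws conditioned on a fixed past.
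\end{remark}

When $H\le1/2$, the order $r_H(t)=t$ is optimal. Indeed, for $dX_t=-X_tdt+dB_t$ in dimension one, $\bar\mu$ is a centered Gaussian law while $X^x_t$ is Gaussian with mean $xe^{-t}$ and bounded variance. The next result deals with $H>1/2$.

\begin{theorem}\label{th:lower}
Let $H>1/2$ and $d=1$.
\begin{itemize}
\item[(i)] Let $b(x)=-x$. Every sequence of times tending to infinity has a subsequence $(t_k)$ for which there exist a smooth function $\sigma:\ER\to(0,1]$ with bounded derivatives, a point $x$ and a constant $C$ such that
\[
\forall k\ge1,\qquad\|\mathcal L(X^x_{t_k})-\bar\mu\|_{TV}\ge e^{-C\,r_H(t_k)}.
\]
\item[(ii)] Let $\sigma=1$ and $b(x)=-x\,\big(2+\sin(5\log(1+x^2))\big)$. There exist $x$ and $C$ such that, for all large $t$,
\[
\|\mathcal L(X^x_t)-\bar\mu\|_{TV}\ge \exp(-C\,t^{2-2H}\log t).
\]
\end{itemize}
\end{theorem}

\begin{remark}
Both examples satisfy $\Hzero$, $\Hun$ with $V(x)=1+x^2$, and $\Hdeux$. Since $d=1$, they also satisfy the Jacobian condition of \cite{FP}. Hence a bound $Ce^{-c\,r(t)}$, with constants depending on the equation and on the starting point, holds for all the equations of \cite{FP} \emph{if and only if} $r=O(r_H)$. By $(ii)$, exponential convergence can fail under $\Hun$ even for additive noise and a Lipschitz drift.
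\end{remark}

The drift in $(ii)$ increases on arbitrarily long intervals. Condition $\Hpun$ forbids this, and it restores the exponential rate.

\begin{theorem}\label{th:exp}
Let $H>1/2$. Assume $\Hpun$, $\Hdeux$ and that $b$ is globally Lipschitz. Then \eqref{eq:main} holds with $t$ in place of $r_H(t)$.
\end{theorem}

\begin{remark}
In \cite{hairer} too, $b$ is globally Lipschitz when $H>1/2$. Theorems \ref{th:main} and \ref{th:exp} thus give exponential convergence in the whole setting of that paper. The drifts considered in \cite{LS} are Lipschitz and satisfy $\Hpun$, whatever the strength of the repulsion. So the threshold asked about in \cite{LS} does not exist, as far as the rate of decay in total variation is concerned.
\end{remark}

\subsection{Scheme of coupling}\label{sec:scheme}

$\rhd$ \emph{Pathwise setting.} We fix $\theta\in(0,H)$, with $\theta>1/(1+\gamma)$ in setting (Y), and $\theta>1/4$, $\theta\ne1/3$ in setting (R). In settings (Y) and (A), a \emph{path} is a locally $\theta$-H\"older function $w$, and $\|w\|_I$ is its $\theta$-H\"older seminorm on the interval $I$.

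In setting (R), a \emph{path} is a function whose dyadic piecewise linear approximations, once lifted, converge locally in $1/\theta$-variation to a $\theta$-H\"older rough path, and $\|w\|_I$ is the homogeneous $\theta$-H\"older norm of the limit. We recall the translation estimate \cite[Section 9.4]{FV}. If $h$ is continuous with locally finite $q$-variation and $\theta+1/q>1$, then the lifted approximations of $w+h$ converge too, and the limits satisfy, on every interval,
\begin{equation}\label{eq:transl}
\|w+h\|_{1/\theta\text{-var}}\le C\big(\|w\|_{1/\theta\text{-var}}+\|h\|_{q\text{-var}}\big).
\end{equation}

In the three settings, $B$ is a.s.\ a path, $\ES\|B\|_{[0,1]}<\infty$ (see \cite{CQ} and \cite[Chapter 15]{FV}), and
\begin{equation}\label{eq:addcontrol}
\|w\oplus u\|_I\le C\big(\|w\|_I+\sup\nolimits_I|u|\big)\qquad\text{if }|I|\le1.
\end{equation}
We write $\Phi_{s,t}(x,w)$ for the value at time $t$ of the solution of \eqref{eq:sde} driven by $w$ and equal to $x$ at time $s$. For a bounded measurable $g:[0,1]\to\ER^d$, we denote by $\varphi^g$ the time-one map of the ordinary equation $\dot y=\sigma(y)g(s)$, and we set $g^{(\delta)}(t)=\delta^{-1}g(1+t/\delta)$ for $t\in[-\delta,0]$. The next proposition is proved in Appendix \ref{app}.

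\begin{prop}\label{prop:path}
Assume $\Hzero$ and either $\Hun$ or $\Hpun$.
\begin{itemize}
\item[(i)] There exist $\rho\in(0,1)$, $C>0$ and a continuous function $\Psi$, with $0\le\Psi(x)\le C(1+|x|)$ and $\lim_{|x|\to\infty}\Psi(x)=\infty$, such that for all $x$, all paths $w$ and $0\le t-s\le1$,
\[
\Psi(\Phi_{s,t}(x,w))\le\rho^{t-s}\Psi(x)+C(1+\|w\|_{[s,t]}).
\]
\item[(ii)] For every $M$ there is $C_M$ such that, if $0\le t-s\le1$ and $|x|,|x'|,\|w\|_{[s,t]},\|u\|_\infty,\|u'\|_\infty\le M$,
\[
|\Phi_{s,t}(x,w\oplus u)-\Phi_{s,t}(x',w\oplus u')|\le C_M(|x-x'|+\|u-u'\|_\infty).
\]
\item[(iii)] For every $M$, $\Phi_{-\delta,0}(x,w\oplus g^{(\delta)})-\varphi^g(x)\to0$ as $\delta\to0$, uniformly over the points $x$, paths $w$ and controls $g$ such that $|x|,\|w\|_{[-1,0]},\|g\|_\infty\le M$.
\end{itemize}
\end{prop}

\noindent$\rhd$ \emph{Splitting.} A \emph{space of loops} of length $T_0\in\mathbb N$ is a finite-dimensional Euclidean space $\UU$ of controls which vanish outside $[-T_0,0]$ and have zero integral. Given such a space and integers $T\ge T_0$ and $N\ge1$, we work on the $N$ blocks
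\[
I_n=[nT,(n+1)T),\qquad N\le n<2N.
\]
Sums over $n$ always run over this range. Set $\iota=1$ if $H>1/2$ and $\iota=0$ otherwise. To $\lambda>0$ and $\xi_n=(\eta_n,\zeta_n)\in\UU\times\ER^d$ we associate the control, carried by $I_n$,
\begin{equation}\label{eq:un}
u_n(t)=\lambda\,\eta_n\big(t-(n+1)T\big)+\iota\,\lambda\,T^{H-1}\zeta_n\un_{I_n}(t).
\end{equation}

\begin{prop}\label{prop:split}
Let $\UU$ be a space of loops and let the $\xi_n$ be independent standard Gaussian vectors. There is $\lambda\in(0,1]$, independent of $T$ and $N$, such that $\lambda\,\ES[\|\eta_n\|_\infty+|\zeta_n|]\le1$ and such that the following holds. For all $T\ge T_0$ and $N\ge1$, there is a process $\tilde B$, independent of $(\xi_n)$, for which $\tilde B\oplus\sum_nu_n$ is a two-sided fBm.
\end{prop}

\noindent$\rhd$ \emph{Coupling.} Let $\mu_1$ and $\mu_2$ be two initial distributions. We first draw the whole of $\tilde B$, which is a.s.\ a path by \eqref{eq:addcontrol}, and then $X^j_0$ with law $\mu_j(\tilde B^-,\cdot)$, $j=1,2$. The process $X^j$ is driven by
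\[
B^j=\tilde B\oplus\sum\nolimits_nu^j_n,
\]
where $u_n^j$ is associated with a vector $\xi^j_n$ by \eqref{eq:un}. These vectors are drawn successively. Let $\mathcal G_n$ be generated by $\tilde B$, $X^1_0$, $X^2_0$ and $(\xi^1_m,\xi^2_m)_{m<n}$, and let $P_n(x,\cdot)$ be the law of $\Phi_{nT,(n+1)T}(x,\tilde B\oplus u_n)$ when $\tilde B$ is frozen and $\xi_n$ is standard Gaussian. Given $\mathcal G_n$:
\begin{itemize}
\item if $X^1_{nT}=X^2_{nT}$, we take $\xi^1_n=\xi^2_n$, standard Gaussian;
\item otherwise, we draw $(X^1_{(n+1)T},X^2_{(n+1)T})$ from the maximal coupling of $P_n(X^1_{nT},\cdot)$ and $P_n(X^2_{nT},\cdot)$, and then $\xi^j_n$ from the standard Gaussian law conditioned on producing the endpoint $X^j_{(n+1)T}$.
\end{itemize}
In both cases, each $\xi^j_n$ is standard Gaussian given $\mathcal G_n$. For fixed $j$, the sequence $(\xi^j_n)$ is thus i.i.d.\ and independent of $(\tilde B,X^j_0)$. Hence $B^j$ is an fBm with past $\tilde B^-$, the law of $X^j_0$ given $B^j$ is $\mu_j(\tilde B^-,\cdot)$, and $X^j$ has the law of $X^{\mu_j}$. Moreover, $B^1-B^2$ is constant after time $2NT$, so that
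\begin{equation}\label{eq:stay}
X^1_{2NT}=X^2_{2NT}\quad\Longrightarrow\quad X^1_s=X^2_s\ \text{ for all }s\ge2NT.
\end{equation}

\noindent$\rhd$ \emph{Admissibility.} For a path $w$, we measure its slope on $I_n$, and its size once this slope is removed, by
\[
m_n(w)=\iota\,\frac{w_{(n+1)T}-w_{nT}}{T},\qquad F_n(w)=\sum_{k=0}^{T-1}\rho^k\,\big\|w\oplus(-m_n(w))\big\|_{I_{n,k}},
\]
where $I_{n,k}=[(n+1)T-k-1,(n+1)T-k]$.

\begin{definition}
Let $K,a\ge1$. The block $I_n$ is \emph{$(K,a)$-admissible} if
\[
\rho^T\Psi(X^1_{nT})\le1,\qquad\rho^T\Psi(X^2_{nT})\le1,\qquad F_n(\tilde B)\le K,\qquad|m_n(\tilde B)|\le Ka.
\]
\end{definition}

This event belongs to $\mathcal G_n$. Proposition \ref{prop:split} is proved in Section \ref{sec:split}. In Section \ref{sec:minor}, we bound from below the probability of coupling on an admissible block, and in Section \ref{sec:adm} we show that half of the blocks are admissible with very high probability. The parameters $T$, $N$ and $a$ are chosen in Section \ref{sec:proof}. Until then, the assumptions of Theorem \ref{th:main} are in force.

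\section{Splitting of the fractional noise}\label{sec:split}

For an interval $I$, define $[h]_I^2$ as
\[
\iint_{I^2}\frac{|h(t)-h(s)|^2}{|t-s|^{2+2H}}\,ds\,dt,\qquad\int_I|h'(t)|^2dt,\qquad\iint_{I^2}\frac{|h'(t)-h'(s)|^2}{|t-s|^{2H}}\,ds\,dt,
\]
for $H<1/2$, $H=1/2$ and $H>1/2$ respectively. The spectral density of the fractional noise is a multiple of $|\omega|^{1-2H}$. The Cameron--Martin space $\CM$ of $(B_t)_{t\in\ER}$ is therefore the homogeneous Sobolev space of order $H+1/2$. It consists of the continuous functions with $h(0)=0$ and $[h]_\ER<\infty$ (and $h'\in L^{1/(1-H)}(\ER)$ if $H>1/2$), and $\|h\|_\CM$ is a constant multiple of $[h]_\ER$. In particular, for non-overlapping intervals $J_i$,
\begin{equation}\label{eq:superadd}
\sum\nolimits_i[h]^2_{J_i}\le C\|h\|^2_\CM.
\end{equation}
Proposition \ref{prop:split} follows from two lemmas.

\begin{lemma}\label{lem:split}
Let $A:\ER^m\to\CM$ be linear with norm at most $1$. On an extension of the probability space, there is a standard Gaussian vector $\xi$ of $\ER^m$ such that $B-A\xi$ is independent of $\xi$.
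\end{lemma}

\begin{proof}
Let $\mathcal I$ be the isometry from $\CM$ to the Gaussian space of $B$, so that $\ES[B_t\,\mathcal I(h)]=h(t)$. Let $(e_i)$ be the canonical basis of $\ER^m$ and $\xi'$ a standard Gaussian vector independent of $B$. Set
\[
\xi=(\mathcal I(Ae_i))_{i\le m}+(\mathrm{Id}-A^*A)^{1/2}\xi'.
\]
The pair $(B,\xi)$ is Gaussian, $\xi$ has covariance $\mathrm{Id}$, and $\ES[B_t\xi_i]=(Ae_i)(t)=\ES[(A\xi)(t)\xi_i]$. Thus $B-A\xi$ and $\xi$ are uncorrelated, hence independent.
\end{proof}

\begin{lemma}\label{lem:step}
Let $H>1/2$ and let $u$ be a compactly supported control whose jumps are at distance at least $\ell$ from each other. Then $\|\int_0^\cdot u\|^2_\CM\le C\ell^{1-2H}\|u\|^2_{L^2}$.
\end{lemma}

\begin{proof}
If $|r|\le\ell$, then $\|u(\cdot+r)-u\|^2_{L^2}$ is $|r|$ times the sum of the squared jumps of $u$, and this sum is at most $4\|u\|^2_{L^2}/\ell$. Hence $\|u(\cdot+r)-u\|^2_{L^2}\le4\min(1,|r|/\ell)\|u\|_{L^2}^2$ for every $r$. We integrate against $|r|^{-2H}dr$, using that $1<2H<2$.
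\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:split}]
Let $h=\int_0^\cdot\sum_nu_n$. By Lemma \ref{lem:split}, it suffices to prove that
\begin{equation}\label{eq:bessel}
\|h\|^2_\CM\le C\lambda^2\sum\nolimits_n|\xi_n|^2
\end{equation}
with $C$ independent of $T$ and $N$, and then to take $\lambda$ small.

If $H\le1/2$, then $\|h\|^2_\CM\le C\int_\ER(|h|^2+|h'|^2)$ because $|\omega|^{2H+1}\le1+\omega^2$. Since loops have zero integral, $h$ vanishes outside the last $T_0$ units of time of the blocks, and on $I_n$ we have $|h|+|h'|\le C\lambda|\eta_n|$. This gives \eqref{eq:bessel}.

If $H>1/2$, we apply Lemma \ref{lem:step} separately to the two terms of \eqref{eq:un}, summed over $n$. The jumps of the first one lie in the integer translates of a finite set determined by $\UU$, so that it contributes at most $C\lambda^2\sum_n|\eta_n|^2$. For the second one, $\ell=T$ and the contribution is at most $CT^{1-2H}\cdot T\cdot\lambda^2T^{2H-2}\sum_n|\zeta_n|^2=C\lambda^2\sum_n|\zeta_n|^2$.
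\end{proof}

\section{Lower bound for the probability of coupling on a block}\label{sec:minor}

This section is devoted to the following result.

\begin{prop}\label{prop:minor}
For every $K\ge1$, there exist a space of loops $\UU$, of some length $T_0$, and constants $c_0\in(0,1)$ and $C_0>0$ such that, for all $T\ge T_0$, $N\ge1$ and $a\ge1$, on the event that $I_n$ is $(K,a)$-admissible,
\[
\PE\big(X^1_{(n+1)T}=X^2_{(n+1)T}\,\big|\,\mathcal G_n\big)\ge\varepsilon:=c_0\exp\big(-\iota\,C_0\,a^2T^{2-2H}\big).
\]
\end{prop}

The main point is a minorization which uses only loops and is uniform in $T$.

\begin{lemma}\label{lem:loop}
For every $K'\ge1$, there exist a space of loops $\UU$, of some length $T_0$, and a ball $O\subset\ER^d$ with the following property. Let $\eta$ be standard Gaussian in $\UU$ and let $\lambda>0$. There is $c>0$ such that
\[
\PE\big(\Phi_{-T,0}(x,w\oplus\lambda\eta)\in A\big)\ge c\,\Leb(A\cap O)
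\]
for all Borel sets $A$, all integers $T\ge T_0$, and all points $x$ and paths $w$ satisfying
\begin{equation}\label{eq:good}
\rho^T\Psi(x)+\sum_{k=0}^{T-1}\rho^k\|w\|_{[-k-1,-k]}\le K'.
\end{equation}
\end{lemma}

\begin{proof}
We assume \eqref{eq:good} throughout. No constant in this proof depends on $T$, $x$ or $w$.

\smallskip
\noindent\textbf{Step 1.} \emph{An a priori bound.} Let $j\in\{1,\dots,T\}$ and let $u$ be a control with $|u|\le2$ on $[-T,-j]$. By Proposition \ref{prop:path}$(i)$ and \eqref{eq:addcontrol},
\begin{equation}\label{eq:apriori}
\Psi(\Phi_{-T,-j}(x,w\oplus u))\le\rho^{T-j}\Psi(x)+C\sum_{k=j}^{T-1}\rho^{k-j}\big(1+\|w\|_{[-k-1,-k]}\big)\le C\rho^{-j}K'.
\end{equation}
We take $j=1$ and apply Proposition \ref{prop:path}$(i)$ once more. This gives $R=R(K')$ such that, for every $\delta\in(0,1)$,
\begin{equation}\label{eq:R}
|u|\le2\text{ on }[-T,-\delta)\quad\Longrightarrow\quad|\Phi_{-T,-\delta}(x,w\oplus u)|\le R.
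\end{equation}

\noindent\textbf{Step 2.} \emph{Steering without drift and noise.} Let $D=\{|z|\le R+1\}$. For $z\in D$ and $s\in[0,1]$, set
\[
g_z(s)=-\sigma((1-s)z)^{-1}z,\qquad\varphi_z=\varphi^{g_z}.
\]
By $\Hdeux$, $(z,s)\mapsto g_z(s)$ is Lipschitz on $D\times[0,1]$, and bounded by some $M$. The function $s\mapsto(1-s)z$ solves $\dot y=\sigma(y)g_z$, so that $\varphi_z(z)=0$. Each $\varphi_z$ is a homeomorphism of $\ER^d$, the maps $(z,y)\mapsto\varphi_z^{\pm1}(y)$ are continuous, and the $\varphi_z^{-1}$ have a common Lipschitz constant $L_0$. We set $r_0=1/(2L_0)$ and $O=\{|y|\le r_0\}$. Then
\begin{equation}\label{eq:inverse}
|y|\le2r_0\quad\Longrightarrow\quad|z-\varphi_z^{-1}(y)|\le1.
\end{equation}

\noindent\textbf{Step 3.} \emph{The loops.} Fix an integer $T_0\ge M+2$. Let $\delta\in(0,1)$ and $J\in\mathbb N$. Let $\UU$ be the space of the controls with zero integral which vanish outside $[-T_0,0)$, are constant on $[-T_0,-\delta)$, and are constant on each of the $J$ equal subintervals of $[-\delta,0)$. Put $\hat g_z(s)=g_z(\lfloor Js\rfloor/J)$ and define $v_z\in\UU$ by
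\[
v_z=\hat g_z^{(\delta)}\ \text{ on }[-\delta,0),\qquad v_z=-\frac1{T_0-\delta}\int_0^1\hat g_z(s)\,ds\ \text{ on }[-T_0,-\delta).
\]
Thus a short and strong push is compensated in advance by a long and weak one. The map $z\mapsto v_z$ is Lipschitz, and $|v_z|\le1$ before time $-\delta$.

Let $\UU_1=\{e\in\UU:\|e\|_\infty\le1\}$. For $e\in\UU_1$, the restriction of $v_z+e$ to $[-\delta,0)$ is of the form $g^{(\delta)}$ with $\|g-g_z\|_\infty\le C/J+\delta$. By Gronwall's lemma, $\|\varphi^g-\varphi_z\|_\infty\le C(1/J+\delta)$. By Proposition \ref{prop:path}$(iii)$, we can therefore fix $J$ and $\delta$, depending only on $K'$, such that
\begin{equation}\label{eq:close}
|\Phi_{-\delta,0}(y,w\oplus(v_z+e))-\varphi_z(y)|\le r_0\qquad\text{for }|y|\le R,\ z\in D,\ e\in\UU_1.
\end{equation}

\noindent\textbf{Step 4.} \emph{A fixed point.} Fix $e\in\UU_1$ and set, for $z\in D$,
\[
p(z)=\Phi_{-T,-\delta}(x,w\oplus(v_z+e)),\quad G_e(z)=\Phi_{-T,0}(x,w\oplus(v_z+e)),\quad\Delta(z)=G_e(z)-\varphi_z(p(z)).
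\]
These maps are continuous, with $|p|\le R$ by \eqref{eq:R} and $|\Delta|\le r_0$ by \eqref{eq:close}. Let $y\in O$. By \eqref{eq:inverse}, the continuous map
\[
z\longmapsto p(z)+z-\varphi_z^{-1}(y-\Delta(z))
\]
sends $D$ into itself. By Brouwer's theorem it has a fixed point $z$. At this point, $\varphi_z(p(z))=y-\Delta(z)$, that is, $G_e(z)=y$. Hence $G_e(D)\supset O$.

\smallskip
\noindent\textbf{Step 5.} \emph{Conclusion.} The position at time $-T_0$ does not depend on $z$ and is bounded by \eqref{eq:apriori}. Also $\|w\|_{[-k-1,-k]}\le\rho^{-T_0}K'$ for $k<T_0$. By Proposition \ref{prop:path}$(ii)$, the maps $G_e$ thus have a Lipschitz constant $L$ which depends only on $K'$. Since $G_e$ maps $G_e^{-1}(A\cap O)$ onto $A\cap O$,
\[
\Leb\{z\in D:G_e(z)\in A\}\ge L^{-d}\,\Leb(A\cap O).
\]
The density of $\lambda\eta$ is at least some $c>0$ on the bounded set $\{v_z+e:z\in D,\ e\in\UU_1\}$. So, for every $z\in D$,
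\[
\PE\big(\Phi_{-T,0}(x,w\oplus\lambda\eta)\in A\big)\ge c\int_{\UU_1}\un_A(G_e(z))\,de.
\]
We average over $z\in D$ and conclude by Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:minor}]
Let $\UU$ and $O$ be given by Lemma \ref{lem:loop} with $K'=1+K+(1-\rho)^{-1}$, and let $\lambda$ be given by Proposition \ref{prop:split}. We condition on $\mathcal G_n$, assume that $I_n$ is admissible, and take $x\in\{X^1_{nT},X^2_{nT}\}$.

If $H\le1/2$, then $x$ and $\tilde B$ satisfy \eqref{eq:good} after a shift of time by $(n+1)T$. Hence $P_n(x,\cdot)\ge c\,\Leb(\cdot\cap O)$.

If $H>1/2$, consider the event $\{|m_n(\tilde B)+\lambda T^{H-1}\zeta_n|\le1\}$. It says that $\zeta_n$ lies in a ball of radius $T^{1-H}/\lambda\ge1$ whose center has norm at most $KaT^{1-H}/\lambda$. Its probability is thus at least $c\exp(-C_0a^2T^{2-2H})$. On this event, the path $w=\tilde B\oplus\lambda T^{H-1}\zeta_n$ satisfies $\sum_k\rho^k\|w\|_{I_{n,k}}\le F_n(\tilde B)+(1-\rho)^{-1}$, so that \eqref{eq:good} holds. Since $\eta_n$ is independent of $\zeta_n$, we get $P_n(x,\cdot)\ge c\exp(-C_0a^2T^{2-2H})\Leb(\cdot\cap O)$.

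In both cases, $P_n(X^1_{nT},\cdot)$ and $P_n(X^2_{nT},\cdot)$ dominate a common measure of the announced mass.
\end{proof}

\section{About the $(K,a)$-admissibility condition}\label{sec:adm}

Set $\nu=\min(1,2-2H)$. Since $\UU$ is chosen in terms of $K$ in Proposition \ref{prop:minor}, it is essential that $K$ does not depend on $\UU$ in the next statement.

\begin{prop}\label{prop:adm}
There exists $K\ge1$ with the following property. For every space of loops, there is $c>0$ such that, for all $T\ge T_0$, $N\ge1$ and $a\ge1$ with $KaT\rho^T\le1$, the probability that fewer than $N/2$ blocks are $(K,a)$-admissible is at most
\[
\bar\mu_1(\Psi>\rho^{-NT})+\bar\mu_2(\Psi>\rho^{-NT})+2e^{-a^2(NT)^\nu}+2e^{-cN}.
\]
\end{prop}

The proof relies on the concentration of the two functionals
\[
S(w)=\sum_{k=0}^{2NT-1}\|w\|_{[k,k+1]},\qquad F(w)=\sum\nolimits_nF_n(w).
\]
Only the first one feels the long memory, because the slopes have been removed from the second one.

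\begin{lemma}\label{lem:shift}
There is $C$, independent of $T$ and $N$, such that for all paths $w$ and all $h\in\CM$,
\[
S(w+h)\le C\big(S(w)+(NT)^{1-\nu/2}\|h\|_\CM\big),\qquad F(w+h)\le C\big(F(w)+\sqrt N\,\|h\|_\CM\big).
\]
\end{lemma}

\begin{proof}
We use the classical fractional Sobolev and Morrey inequalities (see e.g.\ \cite{DPV}). In the forms below they are invariant under dilation, so their constants do not depend on the interval.

\smallskip
\noindent\textbf{Case $H\le1/2$.} Morrey's inequality reads $|h(t)-h(s)|\le C(t-s)^H[h]_{[s,t]}$. Let $q=1/(H+\frac12)$. Since $qH+q/2=1$, H\"older's inequality and the superadditivity of $[h]^2$ show that the $q$-variation of $h$ on $[s,t]$ obeys the same bound. It follows that, for $|I|=1$,
\[
\|w+h\|_I\le C(\|w\|_I+[h]_I).
\]
This is the triangle inequality in setting (A), and a consequence of \eqref{eq:transl} in setting (R), where $\theta+H>1/2$. We sum over the unit intervals, with the weights $1$ for $S$ and $\rho^k$ for $F$, and we use the Cauchy--Schwarz inequality and \eqref{eq:superadd}.

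\smallskip
\noindent\textbf{Case $H>1/2$.} Now $S$ and $F$ are seminorms, so it suffices to bound $S(h)$ and $F(h)$. With $p=1/(1-H)$, the Sobolev and Poincar\'e--Sobolev inequalities read
\[
\|h'\|_{L^p(\ER)}\le C\|h\|_\CM,\qquad\|h'-m_n(h)\|_{L^p(I_n)}\le C[h]_{I_n}.
\]
Moreover $\|g\|_I\le\|g'\|_{L^p(I)}$ when $|I|=1$, since $1-1/p=H>\theta$. By H\"older's inequality, $S(h)\le(2NT)^H\|h'\|_{L^p(\ER)}$, and $H=1-\nu/2$. Finally $F_n(h)\le C[h]_{I_n}$, so that $F(h)\le C\sqrt N\|h\|_\CM$ by \eqref{eq:superadd}.
\end{proof}

\begin{lemma}\label{lem:conc}
There is $C_*$ such that, for all $T,N\ge1$ and $a\ge1$,
\[
\PE(S(B)>C_*aNT)\le e^{-a^2(NT)^\nu},\qquad\PE(F(B)>C_*N)\le e^{-N}.
\]
\end{lemma}

\begin{proof}
Borell's inequality \cite{Bo} states that if $\PE(B\in A)\ge1/2$, then $B\in A+\{h:\|h\|_\CM\le r\}$ outside an event of probability at most $e^{-r^2/2}$. The increments of $B$ are stationary and $\ES|m_n(B)|\le CT^{H-1}\le C$, so that $\ES S(B)\le CNT$ and $\ES F(B)\le CN$. We apply Borell's inequality to the set of paths $\{S\le2\ES S(B)\}$ with $r^2=2a^2(NT)^\nu$, and to $\{F\le2\ES F(B)\}$ with $r^2=2N$. Lemma \ref{lem:shift} gives the result.
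\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:adm}]
Consider the event on which
\[
\Psi(X^j_0)\le\rho^{-NT}\ \text{ and }\ S(B^j)\le C_*aNT\quad(j=1,2),\qquad F(B^1)\le C_*N,\qquad\sum\nolimits_n\|u^1_n\|_\infty\le2N.
\]
We have $\|u^1_n\|_\infty\le\lambda(\|\eta^1_n\|_\infty+|\zeta^1_n|)$. These upper bounds are i.i.d., with mean at most $1$, Gaussian tails and a law independent of $T$. So the last condition fails with probability at most $e^{-cN}$. Since $B^1$ and $B^2$ are fBms, Lemma \ref{lem:conc} shows that the complement of our event has at most the announced probability.

We now work on this event. By Proposition \ref{prop:path}$(i)$,
\[
\Psi(X^j_{nT})\le\rho^{nT}\Psi(X^j_0)+C\sum_{k=0}^{nT-1}\rho^{nT-1-k}\big(1+\|B^j\|_{[k,k+1]}\big).
\]
On $I_n$, the increments of $\tilde B$ are those of $B^1\oplus(-u^1_n)$. By \eqref{eq:addcontrol},
\[
F_n(\tilde B)\le C\big(F_n(B^1)+\|u^1_n\|_\infty\big),\qquad|m_n(\tilde B)|\le\frac1T\sum_{k=0}^{T-1}\|B^1\|_{I_{n,k}}+\|u_n^1\|_\infty.
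\]
Summing over $n$, we find $C_1\ge1$, independent of $\UU$, $T$, $N$ and $a$, such that
\[
\sum\nolimits_n\Psi(X^j_{nT})\le C_1aTN,\qquad\sum\nolimits_nF_n(\tilde B)\le C_1N,\qquad\sum\nolimits_n|m_n(\tilde B)|\le C_1aN.
\]
Set $K=8C_1$. Each of the four inequalities $\Psi(X^1_{nT})\le KaT$, $\Psi(X^2_{nT})\le KaT$, $F_n(\tilde B)\le K$ and $|m_n(\tilde B)|\le Ka$ fails for at most $N/8$ indices. Since $KaT\rho^T\le1$, all the other blocks are admissible.
\end{proof}

\section{Proof of Theorems \ref{th:main} and \ref{th:exp}}\label{sec:proof}

\subsection{Proof of Theorem \ref{th:main}}

\noindent\textbf{The coupling estimate.} Take $K$ from Proposition \ref{prop:adm}, then $\UU$, $T_0$, $c_0$ and $C_0$ from Proposition \ref{prop:minor}. Let $A_n$ be the number of admissible blocks among $I_N,\dots,I_{n-1}$. By Proposition \ref{prop:minor}, and since coupled paths stay together,
\[
(1-\varepsilon)^{-A_n}\un_{\{X^1_{nT}\ne X^2_{nT}\}},\qquad N\le n\le2N,
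\]
is a $(\mathcal G_n)$-supermartingale. Therefore
\begin{equation}\label{eq:supermart}
\PE\big(X^1_{2NT}\ne X^2_{2NT},\ A_{2N}\ge N/2\big)\le e^{-\varepsilon N/2}.
\end{equation}
Let $t$ be large. We choose $T$ and $a$ as follows, and set $N=\lfloor t/(2T)\rfloor$, so that $t/4\le NT\le t/2$.

\smallskip
\noindent$\rhd$ If $H\le1/2$, we take $a=1$ and a fixed $T\ge T_0$ with $KT\rho^T\le1$. Then $a^2(NT)^\nu$, $N$ and $\varepsilon N$ are all at least $ct$.

\smallskip
\noindent$\rhd$ If $H>1/2$, we take
\[
T=\Big\lceil\frac{2\log\log t}{\log(1/\rho)}\Big\rceil,\qquad a^2=\frac{(H-\frac12)\log t}{C_0\,T^{2-2H}}.
\]
For large $t$ we have $T\ge T_0$, $a\ge1$ and $KaT\rho^T\le KaT(\log t)^{-2}\le1$. Moreover $a^2(NT)^{2-2H}\ge c\,r_H(t)$. Finally $\varepsilon=c_0t^{1/2-H}$, so that $N\ge\varepsilon N\ge c\,t^{3/2-H}/T\ge c\,r_H(t)$, because $3/2-H>2-2H$.

\smallskip
In both cases, \eqref{eq:stay}, \eqref{eq:supermart} and Proposition \ref{prop:adm} give, with constants independent of $\mu_1$ and $\mu_2$,
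\begin{equation}\label{eq:two}
\PE\big(\exists s\ge t:\ X^1_s\ne X^2_s\big)\le Ce^{-c\,r_H(t)}+\bar\mu_1(\Psi>\rho^{-t/4})+\bar\mu_2(\Psi>\rho^{-t/4}).
\end{equation}

\noindent\textbf{Existence.} We use the Krylov--Bogoliubov argument. By Proposition \ref{prop:path}$(i)$, $\sup_t\ES\Psi(X^0_t)<\infty$. The measures $t^{-1}\int_0^t(\delta_0\otimes\PE_H)\mathcal Q_s\,ds$ all have second marginal $\PE_H$, so they are tight. Let $\mu$ be a limit point as $t\to\infty$. It is an initial distribution with $\int\Psi d\bar\mu<\infty$. If $f$ is bounded and continuous, then $\mathcal Q_sf(x,w)$ is bounded, measurable in $w$ and, for $\PE_H$-almost every $w$, continuous in $x$. Since the second marginal is fixed, the weak convergence extends to such test functions: apply Lusin's theorem to $w\mapsto\mathcal Q_sf(\cdot,w)$, and then Tietze's theorem. Hence $\mu(\mathcal Q_sf)=\mu(f)$, and $\mu$ is invariant.

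\smallskip
\noindent\textbf{Uniqueness.} Let $\mu_1$ and $\mu_2$ be invariant. Since $B^1-B^2$ is constant after time $t$, \eqref{eq:two} shows that the two variables $(X^j_{2t},(B^j_{2t+s}-B^j_{2t})_{-t\le s\le0})$ are equal with a probability tending to $1$. Their laws are projections of $\mu_1$ and $\mu_2$. Letting $t\to\infty$, we see that $\mu_1$ and $\mu_2$ have the same finite-dimensional marginals, so that $\mu_1=\mu_2$.

\smallskip
\noindent\textbf{Conclusion.} We apply \eqref{eq:two} to $\mu_0$ and $\mu$. By Markov's inequality, $\bar\mu(\Psi>\rho^{-t/4})\le C\rho^{t/4}$. Since $\Psi(x)\le C(1+|x|)$, we also have $\{\Psi>\rho^{-t/4}\}\subset\{|x|>e^{ct}\}$ for some $c>0$ and all large $t$. This proves \eqref{eq:main} for large $t$, and for all $t\ge16$ after increasing $C$.\qed

\subsection{Proof of Theorem \ref{th:exp}}

Here the probability of coupling can be bounded from below whatever $\tilde B$ is. Let $L$ be the Lipschitz constant of $b$ and let $\delta\in(0,1/2]$ satisfy $e^{L\delta}\le3/2$. We use the coupling of Section \ref{sec:scheme} with $T=1$ and with \eqref{eq:un} replaced by
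\[
u_n=\lambda\delta^{-1}\sigma^{-1}\xi_n\,\un_{[n+1-\delta,n+1)},\qquad\xi_n\in\ER^d.
\]
By Lemmas \ref{lem:split} and \ref{lem:step}, the splitting holds for some $\lambda>0$ independent of $N$.

Freeze $\tilde B$ and let $G_x(\xi)=\Phi_{n,n+1}(x,\tilde B\oplus u_n)$ for $\xi_n=\xi$. The solutions associated with $\xi$ and $\xi'$ agree until time $n+1-\delta$. By Gronwall's lemma, their distance at time $n+1-\delta+s$ is at most $\lambda|\xi-\xi'|e^{Ls}$. Inserting this in the equation, we get
\[
|G_x(\xi)-G_x(\xi')-\lambda(\xi-\xi')|\le\lambda(e^{L\delta}-1)|\xi-\xi'|\le\tfrac\lambda2|\xi-\xi'|.
\]
So $G_x$ is a $\frac{3\lambda}2$-Lipschitz bijection of $\ER^d$, and $|G_x^{-1}(y)|\le2|y-G_x(0)|/\lambda$. It follows that
\[
P_n(x,dy)\ge c\exp\big(-2\lambda^{-2}|y-G_x(0)|^2\big)\,dy.
\]
By $\Hpun$, the difference $\Delta$ of two solutions driven by the same path satisfies $\frac d{ds}|\Delta|^2\le2\beta_0-2\kappa_0|\Delta|^2$. In particular, $|G_x(0)-G_{x'}(0)|\le e^{-\kappa_0}|x-x'|+\sqrt{\beta_0/\kappa_0}$.

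Set $D_n=|X^1_n-X^2_n|$. The last two bounds show that, for every $R$, there is $\varepsilon_R\in(0,1)$ such that $\PE(X^1_{n+1}=X^2_{n+1}|\mathcal G_n)\ge\varepsilon_R$ on $\{D_n\le R\}$. We also have
\[
D_N\le e^{-\kappa_0N}D_0+C,\qquad D_{n+1}\le e^{-\kappa_0}D_n+C(1+|\xi^1_n|+|\xi^2_n|).
\]
With probability at least $1-2e^{-cN}$, $\sum_n|\xi^j_n|\le2\sqrt d\,N$ for $j=1,2$. If moreover $D_0\le e^{\kappa_0N}$, then $\sum_nD_n\le C_2N$ for a constant $C_2$, so that $D_n\le R:=2C_2$ for at least $N/2$ indices. Arguing as for \eqref{eq:supermart}, we obtain
\[
\PE(X^1_{2N}\ne X^2_{2N})\le\PE(D_0>e^{\kappa_0N})+2e^{-cN}+e^{-\varepsilon_RN/2}.
\]
We take $N=\lfloor t/2\rfloor$, $\mu_1=\mu_0$ and $\mu_2=\mu$. Under $\Hpun$, the function $\Psi$ built in Appendix \ref{app} is a positive power of $|x|$, so that $\bar\mu(|x|>e^{\kappa_0N}/2)\le Ce^{-cN}$. The result follows.\qed

\section{Proof of Theorem \ref{th:lower}}\label{sec:lower}

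In both examples, $b$ is odd and $\sigma$ is even with values in $(0,1]$. The map $\Lambda(x)=\int_0^xdz/\sigma(z)$ is an odd increasing diffeomorphism of $\ER$, and $Y=\Lambda(X)$ solves
\begin{equation}\label{eq:lamperti}
dY_t=f(Y_t)\,dt+dB_t,\qquad f=(b/\sigma)\circ\Lambda^{-1}.
\end{equation}
Let $Y^{\pm}$ be the solutions started from $\pm R$ and driven by the same $B$, and let $x=\Lambda^{-1}(R)$. The law $\bar\mu$ is symmetric by uniqueness, and $X_t^{-x}$ has the law of $-X^x_t$. Moreover $Y^-\le Y^+$. Hence, for every $y_*$,
\begin{equation}\label{eq:sep}
2\|\mathcal L(X^x_t)-\bar\mu\|_{TV}\ge\|\mathcal L(Y^+_t)-\mathcal L(Y^-_t)\|_{TV}\ge\PE(Y^-_t\le y_*<Y^+_t).
\end{equation}
The next lemma bounds the last probability when a constant slope $\alpha$ in the noise makes $y_*$ repulsive.

\begin{lemma}\label{lem:trap}
There exist $R\ge8$ and $c_1,C>0$, depending only on $H$, such that the following holds. Let $y_*,\alpha>0$ and $L\ge a\ge1$ satisfy
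\begin{equation}\label{eq:rep}
\mathrm{sgn}(y-y_*)\,(f(y)+\alpha)\ge\begin{cases}1&\text{if }1\le|y-y_*|\le2L,\\ a&\text{if }L\le|y-y_*|\le2L.\end{cases}
\end{equation}
Let $M\ge\max(1,y_*)$ be a bound for $|f|$ on $[-2R,y_*+2R]$. Then, for $1\le t\le c_1\exp(c_1a^{2H}L^{2-2H})$,
\[
\PE(Y^-_t<y_*<Y^+_t)\ge\tfrac12\exp\big(-C(\alpha^2t^{2-2H}+M^4)\big).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{The event.} Let $A$ be the set of continuous functions $z$ such that
\begin{equation}\label{eq:A}
|z_s|\le R/2+s\quad(s\ge0),\qquad|z_v-z_u|<L+a(v-u)\quad(0\le u\le v\le t).
\end{equation}
Since $B_s/s\to0$, we can fix $R\ge8$ such that $B$ satisfies the first condition with probability at least $3/4$. For the second one, cover $[0,t]$ by at most $2t$ consecutive intervals of length $L/a\ge1$. An interval $[u,v]$ is covered by at most $2+a(v-u)/L$ of them, so it suffices that the oscillation of $B$ be smaller than $L/2$ on each one. By scaling and Gaussian concentration, this fails with probability at most $Ct\exp(-cL^2(L/a)^{-2H})$, which is at most $1/4$ if $c_1$ is small. Thus $\PE(B\in A)\ge1/2$.

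Let $\delta=1/M$ and $h=\int_0^\cdot(y_*\delta^{-1}\un_{[0,\delta)}+\alpha\un_{[\delta,t)})$. By Lemma \ref{lem:step}, applied to each term, $\|h\|^2_\CM\le C(M^4+\alpha^2t^{2-2H})$. Since $A=-A$, the Cameron--Martin formula gives
\[
\PE(B-h\in A)=e^{-\|h\|_\CM^2/2}\,\ES[\un_A(B)\cosh\mathcal I(h)]\ge\tfrac12e^{-\|h\|^2_\CM/2}.
\]

\noindent\textbf{Step 2.} \emph{Separation.} Assume that $z=B-h\in A$. We show that $W=Y^+-y_*$ is positive at time $t$; the proof that $Y^-_t<y_*$ is symmetric. On $[0,\delta]$, we have $|z|\le R/2+1$ and $0\le h\le y_*$, and the drift contributes at most $M\delta=1$ as long as the solution stays in $[-2R,y_*+2R]$. Hence $Y^\pm$ do stay in this interval, and
\[
W_s\ge R-1+z_s+\int_\delta^s(f(Y^+_r)+\alpha)\,dr,\qquad\delta\le s\le t.
\]
In particular $W_\delta\ge2$. Let $\tau=\inf\{s\ge\delta:W_s\ge2L\}$. On $[\delta,\tau\wedge t]$, as long as $W\ge1$, \eqref{eq:rep} and \eqref{eq:A} give $W_s\ge R-1+z_s+s-\delta\ge R/2-2\ge2$. So $W\ge2$ on this whole interval.

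Suppose now that $W$ hits $L$ in $[\tau,t]$, for the first time at $v$, and let $u$ be the last time before $v$ at which $W=2L$. Then $-L=W_v-W_u\ge a(v-u)+z_v-z_u>-L$, a contradiction. Hence $W_t>0$.
\end{proof}

\noindent\textbf{Proof of $(i)$.} For large $t$, define $a=a(t)$ by
\[
t=c_1\exp(c_1a^{2H}L^{2-2H}),\qquad L=\tfrac18\,a\log a.
\]
Then $\log t$ is of order $a^2(\log a)^{2-2H}$ and $\log\log t$ is of order $\log a$, so that
\begin{equation}\label{eq:at}
a^2t^{2-2H}\le C\,r_H(t).
\end{equation}
We extract from the given sequence a subsequence $(t_k)$ such that the numbers $a_k=a(t_k)$ satisfy $a_{k+1}\ge a_k^4$, with $a_1$ large.

Let $q$ be a smooth nonincreasing function equal to $3$ on $(-\infty,-2]$, to $2-s/2$ on $[-1,1]$ and to $1$ on $[2,\infty)$. Let $J_k=[a_k^{1/4},a_k^{3/4}]$. Choose smooth functions $\chi_k:\ER\to[0,1]$, equal to $1$ on $J_k$ and to $0$ at distance more than $1$ from $J_k$, with derivatives of each order bounded uniformly in $k$. Their supports are disjoint. Define $\sigma$ as the even function given, for $x\ge0$, by
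\[
\sigma(x)=1+\sum_k\chi_k(x)\Big(\frac{x}{a_k\,q(x-\sqrt{a_k})}-1\Big).
\]
Since $1\le x\le a_k$ on the support of $\chi_k$, $\sigma$ is smooth, takes its values in $(0,1]$ and has bounded derivatives. Also $\sigma\ge1/(3a_k)$ on $[0,a_k^{3/4}]$.

Fix $k$, write $a=a_k$, and set $y_*=\Lambda(\sqrt a)$ and $\alpha=2a$. As long as $x=\Lambda^{-1}(y)$ belongs to $J_k$,
\[
f(y)+\alpha=a\big(2-q(x-\sqrt a)\big),\qquad\frac{d\log x}{dy}=\frac{\sigma(x)}x\in\Big[\frac1{3a},\frac1a\Big].
\]
If $|y-y_*|\le2L=\frac14a\log a$, we therefore have $x\in J_k$ and $|\log(x/\sqrt a)|\ge|y-y_*|/(3a)$, and $f(y)+\alpha$ has the sign of $y-y_*$. If in addition $|y-y_*|\ge1$, then $|x-\sqrt a|\ge1/(4\sqrt a)$, so that $|f(y)+\alpha|\ge\sqrt a/8\ge1$. If $|y-y_*|\ge L$, then $|x-\sqrt a|\ge\sqrt a(1-a^{-1/24})\ge2$, so that $|f(y)+\alpha|=a$. This proves \eqref{eq:rep}.

Finally $y_*\le3a^{3/2}$, and $|f(y)|\le3a^{7/4}$ for $|y|\le y_*+2L$. Since $L\ge R$, we can take $M=3a^2$. By \eqref{eq:sep} and Lemma \ref{lem:trap}, the solution started from $x=\Lambda^{-1}(R)$ satisfies
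\[
\|\mathcal L(X^x_{t_k})-\bar\mu\|_{TV}\ge\tfrac14\exp\big(-C(a_k^2t_k^{2-2H}+a_k^8)\big).
\]
We conclude with \eqref{eq:at} and the bound $a_k^8\le C(\log t_k)^4$.\qed

\medskip
\noindent\textbf{Proof of $(ii)$.} Here $f=b$. Let $\phi(y)=5\log(1+y^2)$ and define $y_k>0$ by $\phi(y_k)=(2k+1)\pi$, so that $y_{k+1}/y_k$ is bounded. Let $k$ be large and $|y-y_k|\le y_k/20$. Then $8\le y\phi'(y)\le10$ and $|\phi(y)-\phi(y_k)|\le10/19<\pi/3$, whence
\[
b'(y)=-2-\sin\phi(y)-y\phi'(y)\cos\phi(y)\ge1.
\]
Thus \eqref{eq:rep} holds with $y_*=y_k$, $\alpha=-b(y_k)=2y_k$ and $L=a=y_k/40$, and we can take $M=3(y_k+2R)$. For large $t$, let $k$ be the smallest index such that $t\le c_1\exp(c_1(y_k/40)^2)$. Then $y_k^2\le C\log t$, and the result follows from \eqref{eq:sep} and Lemma \ref{lem:trap}.\qed

\appendix
\section{Proof of Proposition \ref{prop:path}}\label{app}

The equation is well posed by \cite{NR} in setting (Y) and by \cite[Section 3]{RS} in setting (R). In setting (A) it is an ordinary equation for $X-\sigma w$, and the proof of $(i)$ excludes explosion. Driving it by $w\oplus u$ amounts to replacing $b$ by $b+\sigma u(t)$.

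\smallskip
\noindent\textbf{Flow decomposition.} Let $\psi_{s,t}$ be the flow of $dy=\sigma(y)dw$. We use the following facts (see \cite[Section 2]{RS} and \cite[Theorems 10.14, 10.26 and Proposition 11.11]{FV}; they are trivial in setting (A)). The $\psi_{s,t}$ form a flow of $\mathcal C^1$-diffeomorphisms. If $(t-s)^\theta\|w\|_{[s,t]}\le\epsilon\le1$, then
\begin{equation}\label{eq:flow}
\sup_y\Big(|\psi_{s,t}(y)-y|+|D\psi_{s,t}(y)-\mathrm{Id}|+|D\psi_{s,t}(y)^{-1}-\mathrm{Id}|\Big)\le C\epsilon,
\end{equation}
and, in settings (R) and (A), $\|D^2\psi_{s,t}\|_\infty\le C$.

If $X_t=\Phi_{s,t}(x,w\oplus u)$, then $Y_t=\psi_{s,t}^{-1}(X_t)$ satisfies $Y_s=x$ and
\begin{equation}\label{eq:Y}
\dot Y_t=D\psi_{s,t}(Y_t)^{-1}\big(b(X_t)+\sigma(X_t)u(t)\big).
\end{equation}
This is obvious in setting (A), and it is the construction of the solution in \cite{RS} in setting (R). In setting (Y), Young's inequality gives $X_{t+r}-\psi_{t,t+r}(X_t)=\int_t^{t+r}(b(X)+\sigma(X)u)+O(r^{2\theta})$, with $2\theta>1$. Then \eqref{eq:Y} follows from the identity $Y_{t+r}-Y_t=\psi_{s,t+r}^{-1}(X_{t+r})-\psi^{-1}_{s,t+r}(\psi_{t,t+r}(X_t))$.

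\smallskip
\noindent\textbf{Proof of $(i)$.} Assume $\Hun$ and take $u=0$. On an interval where \eqref{eq:flow} holds, $|X-Y|\le C\epsilon$. Since $\nabla V$ and $\sqrt V$ are Lipschitz and $1+|b|+|\nabla V|\le C\sqrt V$,
\[
\frac d{dt}V(Y_t)\le(\nabla V(X_t)|b(X_t))+C\epsilon V(Y_t)\le\beta_0-(\kappa_0-C\epsilon)V(Y_t).
\]
Fix $\epsilon$ such that $C\epsilon\le\kappa_0/2$ in the last expression. On such an interval, of length at most $1$, we get $\sqrt V(X_t)\le e^{-\kappa_0(t-s)/4}\sqrt V(X_s)+C$. A general interval $[s,t]$ of length at most $1$ can be cut into at most $C(1+\|w\|_{[s,t]})^{1/\theta}$ such intervals. Hence
\[
\sqrt V(X_t)\le e^{-\kappa_0(t-s)/4}\sqrt V(X_s)+C(1+\|w\|_{[s,t]})^{1/\theta}.
\]
Raising this to the power $\theta$ gives $(i)$ with $\Psi=V^{\theta/2}$.

Assume now $\Hpun$, with $|b(x)|\le C(1+|x|)^m$ and $m\ge1$. With $z_r=\sigma(w_r-w_s)$ and $Y=X-z$,
\[
\tfrac12\tfrac d{dr}|Y_r|^2=(b(Y_r+z_r)|Y_r)\le\beta_0-\kappa_0|Y_r|^2+|b(z_r)||Y_r|\le-\tfrac{\kappa_0}2|Y_r|^2+C(1+\|w\|_{[s,t]})^{2m}.
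\]
Thus $|X_t|\le e^{-\kappa_0(t-s)/2}|X_s|+C(1+\|w\|_{[s,t]})^m$, and $(i)$ holds with $\Psi(x)=|x|^{1/m}$.

\smallskip
\noindent\textbf{Proof of $(ii)$.} By $(i)$ and \eqref{eq:addcontrol}, the two solutions $X$ and $X'$ stay in a ball depending only on $M$, on which $b$ is bounded and Lipschitz. It suffices to prove the estimate on intervals $I=[s,s+\tau]$, for some $\tau$ depending only on $M$, and to iterate.

In settings (R) and (A), the right-hand side of \eqref{eq:Y}, with $X_t=\psi_{s,t}(Y_t)$, is Lipschitz in $(Y_t,u(t))$ on bounded sets, and Gronwall's lemma applies.

In setting (Y), Young's inequality gives $\|X\|_I\le C(1+\tau^\theta\|X\|_I)$, so that $\|X\|_I$ and $\|X'\|_I$ are bounded for small $\tau$. Let $\Delta=X-X'$. The $\gamma\theta$-H\"older seminorm of $\sigma(X)-\sigma(X')=\int_0^1D\sigma(X'+r\Delta)\Delta\,dr$ on $I$ is then at most $C(|\Delta_s|+\|\Delta\|_I)$. Since $\theta+\gamma\theta>1$, Young's inequality yields
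\[
\|\Delta\|_I\le C\big(|\Delta_s|+\|u-u'\|_\infty\big)+C(\tau^{\gamma\theta}+\tau)\|\Delta\|_I,
\]
and the last term is absorbed for small $\tau$.

\smallskip
\noindent\textbf{Proof of $(iii)$.} We use \eqref{eq:flow} and \eqref{eq:Y} on $[-\delta,0]$, with $\epsilon=M\delta^\theta$. The function $y(r)=Y_{\delta(r-1)}$, $r\in[0,1]$, starts from $x$. As long as $|y|\le M(1+\|\sigma\|_\infty)+1$, it satisfies $|\dot y-\sigma(y)g|\le C_M\delta^\theta$. The solution of $\dot y=\sigma(y)g$ started from $x$ is bounded by $M(1+\|\sigma\|_\infty)$. For small $\delta$, Gronwall's lemma thus shows that $y$ never leaves the above ball and that $|y(1)-\varphi^g(x)|\le C_M\delta^\theta$. Since $|X_0-y(1)|\le CM\delta^\theta$, the proof is complete.\qed

\end{document}
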